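\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{open}[theorem]{Open question}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\renewcommand{\H}{\mathbb H}
\renewcommand{\d}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\sr}{\mathsf r}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}

\title[Recovering SLE from its loop decoration]{Recovering an SLE curve from its Brownian loop decoration}
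\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The conformal restriction measures are built by attaching to an SLE$_\kappa$ curve, $\kappa<8/3$, the loops that it meets in an independent Brownian loop soup. We prove that for every $\kappa\neq2$ this operation can be undone: the curve is a measurable function of the closed set formed by the curve and the attached loops. Earlier results recover only the law of the curve from the law of this set.

More generally, when the intensity of the soup is not an integer, one measurable map recovers almost surely every connected set whose local Minkowski dimension lies strictly between $1$ and $2$. The map counts the places where small obstacles fit in the complement of the set, with signs chosen so that Brownian paths contribute almost nothing.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

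\section{Introduction and main results}

\subsection{Background and overview}
In 2003, Lawler, Schramm and Werner \cite{LSW03} classified the random hulls of the half-plane that satisfy conformal restriction. Their construction starts from a chordal SLE$_\kappa$ with $\kappa<8/3$, attaches to it every loop that it meets in an independent Brownian loop soup \cite{LW04} of a suitable intensity $\lambda$, and fills in the holes. We call the middle step \emph{decoration}. Infinitely many overlapping loops are attached to each piece of the curve, and once only the union is kept, it is unclear what remains of the curve. For $\kappa=2$, where $\lambda=1$, the union is just a Brownian trace. This was conjectured in \cite{LW04} and proved in the radial setting in \cite{SS18}.

Werner asked whether the law of a decorated hull determines the law of the original one \cite[Section 8.3, Question 2]{Wer05}. This question has been answered recently. For $\lambda\le1$, Cai \cite{Cai26} constructed random sets, the loop-catchers, whose decoration is a Brownian trace, and used them to prove uniqueness in law. Cai, Li and Shiraishi \cite{CLS26} carried this method to three dimensions. Xie \cite{Xie26} then answered Werner's question for filled planar hulls at every intensity, by testing against SLE arcs.

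All these results concern laws. They leave open the almost sure version of the question: \emph{does one sample of the decorated set determine the curve?} We show that it does for every $\kappa\in(0,8/3)\setminus\{2\}$. We work with the decorated set before its holes are filled, so our theorem does not contain that of \cite{Xie26}.

For most intensities the reason has nothing to do with SLE. When $\lambda$ is not an integer, the loops leave a mark along any sufficiently fractal connected set, and no finite union of Brownian paths can imitate this mark. When $\lambda\ge2$ is an integer this mark disappears, and we use instead the fact that the restriction exponent of the curve is smaller than $\lambda$.

\subsection{Recovery of decorated sets}
We begin with some definitions. Throughout the paper, $D\subset\C$ is a bounded domain, and $\cF$ is the space of relatively closed subsets of $D$. Its $\sigma$-algebra is generated by the events $\{F\cap A=\emptyset\}$ with $A\subset D$ compact.

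\smallskip\noindent\textbf{Decoration.}
The Brownian loop measure is
\[
\mu=\int_0^\infty\frac{\d t}{2\pi t^2}\int_\C\d z\;\P^t_{z,z},
\]
where $\d z$ is area and $\P^t_{z,z}$ is the law of the Brownian bridge of duration $t$ from $z$ to $z$. For an open set $\Omega$, let $m_\Omega(A,A')$ be the $\mu$-mass of the loops in $\Omega$ that meet both $A$ and $A'$. The loop soup of intensity $\lambda>0$ is the Poisson process $\mathcal L$ of loops in $D$ with intensity $\lambda\mu$. The \emph{decoration} of $K\in\cF$ is the random element of $\cF$ given by
\[
L=L(K):=K\cup\bigcup_{\ell\in\mathcal L:\ \ell\cap K\neq\emptyset}\ell .
\]
If $K$ is random, the soup is taken independent of $K$. For deterministic $K$,
\begin{equation}\label{E:avoid}
\P(L\cap A=\emptyset)=\ind_{K\cap A=\emptyset}\,e^{-\lambda m_D(K,A)}.
\end{equation}

For $\kappa\in(0,8/3)$, the intensity used in \cite{LSW03}, the restriction exponent and the dimension of the curve are, in our normalisation,
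\begin{equation}\label{E:param}
\lambda(\kappa)=\frac{(8-3\kappa)(6-\kappa)}{4\kappa},\qquad h=\frac{6-\kappa}{2\kappa},\qquad d=1+\frac\kappa8 .
\end{equation}

\begin{theorem}[Recovery of SLE]\label{T:sle}
Let $\kappa\in(0,8/3)$ with $\kappa\neq2$, and let $\lambda=\lambda(\kappa)$. Let $D$ be simply connected and let $\gamma\in\cF$ be the trace of a chordal SLE$_\kappa$ in $D$. There is a measurable map $\cR:\cF\to\cF$ such that $\cR(L(\gamma))=\gamma$ almost surely.
\end{theorem}

By conformal invariance, the same holds in the half-plane.

\begin{definition}\label{D:adm}
A non-empty set $K\in\cF$ is \emph{admissible} if its closure in $\C$ is connected and if, for every open disc $U$ that meets $K$ and satisfies $\overline U\subset D$, the upper Minkowski dimension of $K\cap U$ belongs to $(1,2)$.
\end{definition}

\begin{theorem}[Non-integer intensities]\label{T:general}
There is a measurable map $\cR:\cF\to\cF$ such that, for every non-integer $\lambda>0$ and every admissible $K$, we have $\cR(L(K))=K$ almost surely.
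\end{theorem}

In particular, at these intensities the law of a random admissible set, holes included, is determined by the law of its decoration. The cases that we do not treat are listed in Section \ref{S:open}.

\smallskip\noindent\textbf{Proof strategy.}
The following informal computation explains the role of the integers. Take a tiny disc of radius $\rho$ and set $t\approx1/\log(1/\rho)$. Up to powers of $\rho$, the probability that a Brownian path avoids the disc is an affine function of $t$. For finitely many independent paths it is therefore a polynomial. For $L(K)$ it is $(1-tg)^\lambda$, where $g$ is the amount by which $K$ lowers the logarithm of the conformal radius seen from the disc. A finite difference of high order in $t$ kills the polynomial. If $\lambda\notin\Z$, it does not kill $(1-tg)^\lambda$, and the sign of the result does not depend on $g$.

To turn this into a statement about one sample, we will:
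\begin{itemize}
\item build signed combinations of avoidance events at scale $\eps$ whose mean is negligible for any family of Brownian paths;
\item integrate them over all positions, and show that the positions away from $K$ contribute $O(\eps)$;
\item show that the positions near $K$ contribute roughly the area of the $\eps$-neighbourhood of $K$, which is much larger than $\eps$ in dimension greater than $1$.
\end{itemize}
Expansions in powers of $1/\log(1/\rho)$ are classical for the planar Wiener sausage \cite{LG90}. Here their order has to grow as $\eps\to0$.

\subsection{Organisation and notations}
Section \ref{S:disc} computes the probability of avoiding a small disc. Section \ref{S:blind} defines the map $\cR$ and gives a criterion for it to detect $K$. Theorem \ref{T:general} is proved in Section \ref{S:nonint}, and Theorem \ref{T:sle} in Section \ref{S:int}. Appendix \ref{A:gap} contains an analytic lemma. We use the following notations.
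\begin{itemize}
\item $\eps=2^{-n}$ and $\Lambda=\log(1/\eps)$. Asymptotics are as $n\to\infty$. Constants $c,C$ may depend on $D$, $K$, $\lambda$ and other fixed parameters, but not on $n$ or on the position $x$.
\item $B(x,r)$ is an open disc, $\overline B(x,r)$ its closure, and $R=2\diam D$.
\item $|X|$ is the area of $X$, and $K^r=\{x:\dist(x,K)\le r\}$.
\item $\P^\Omega$ and $\E^\Omega$ refer to the decoration of $K$ that uses only the loops contained in $\Omega$.
\end{itemize}

\section{Avoiding a small disc}\label{S:disc}

For a bounded open set $\Omega$, let $G_\Omega$ be the Green function, and define $\sr_\Omega(x)$ by $G_\Omega(x,y)=\log(1/|x-y|)+\sr_\Omega(x)+o(1)$ as $y\to x$. This quantity increases with $\Omega$, and lies between $\log\dist(x,\partial\Omega)$ and $\log\diam\Omega$. Suppose that $\C\setminus\Omega$ contains a continuum having a point within distance $\delta$ of $x$ and another at distance at least $2\delta$. Sending the second point to infinity and applying Koebe's theorem gives
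\begin{equation}\label{E:koebe}
\sr_\Omega(x)\le\log(8\delta).
\end{equation}

We also need a standard estimate on $\mu$. For $x\in D$ and $2\sigma\le\varrho\le\diam D$,
\begin{equation}\label{E:mass}
m_D\big(\overline B(x,\sigma),\C\setminus B(x,\varrho)\big)\le C\log\frac{\log(R/\sigma)}{\log(\varrho/\sigma)}.
\end{equation}
Indeed, root each loop at its farthest point from $x$, as in \cite{LW04}. The loops for which this distance lies in $[u,2u]$ and which meet $\overline B(x,\sigma)$ have mass at most $C/\log(u/\sigma)$. Then sum over $u=2^j\varrho$.

\begin{lemma}\label{L:loops}
Let $\Omega\subset D$ be open, $\overline B(x,\delta)\subset\Omega\setminus K$ and $\rho<\delta$. If $\theta:=(\rho/\delta)\log(R/\rho)$ is small enough, then
\[
\exp\big(-m_\Omega(K,\overline B(x,\rho))\big)=\frac{\log(1/\rho)+\sr_{\Omega\setminus K}(x)}{\log(1/\rho)+\sr_\Omega(x)}\,\big(1+O(\theta)\big).
\]
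\end{lemma}

\begin{proof}
The function $G_\Omega(x,y)-\log(\delta/|x-y|)$ is non-negative and harmonic in $B(x,\delta)$. By Harnack's inequality, $G_\Omega(x,\cdot)=(\log(1/\rho)+\sr_\Omega(x))(1+O(\rho/\delta))$ on $\partial B(x,\rho)$. By optional stopping, Brownian motion from $y$ hits $\overline B(x,\rho)$ before leaving $\Omega$ with probability
\begin{equation}\label{E:hit}
\pi(y)=\frac{G_\Omega(x,y)}{\log(1/\rho)+\sr_\Omega(x)}\,\big(1+O(\rho/\delta)\big).
\end{equation}
Let $P$ be the sub-Markov kernel on $\partial B(x,\delta)$ obtained by running Brownian motion in $\Omega$ until it hits $\overline B(x,\rho)$, and then until it exits $B(x,\delta)$. Sorting loops by their number of crossings gives the usual formula
\[
m_\Omega\big(\overline B(x,\rho),\partial B(x,\delta)\big)=\sum_{j\ge1}\frac1j\operatorname{tr}P^j ;
\]
see \cite[Section 2]{Dub09}. The density of $P(y,\cdot)$ with respect to the uniform probability measure is $\pi(y)(1+O(\rho/\delta))$, and the average of $G_\Omega(x,\cdot)$ over $\partial B(x,\delta)$ is $\log(1/\delta)+\sr_\Omega(x)$. The sum is therefore
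\[
-\log\Big(\frac{\log(\delta/\rho)}{\log(1/\rho)+\sr_\Omega(x)}+O(\rho/\delta)\Big)=\log\frac{\log(1/\rho)+\sr_\Omega(x)}{\log(\delta/\rho)}+O(\theta).
\]
Subtract the same formula for $\Omega\setminus K$.
\end{proof}

We will use this lemma in the following form. Let $T=N\Lambda$, where $N\ge10$ is a fixed integer. For a compact set $A\subset\overline B(0,1)$ and $\tau>0$, write $A[\tau]=A\cup\overline B(0,e^{-\tau})$, and set $A[\infty]=A$. Let $B\subset D$ be a disc containing $B(x,4\eps)$, put $\Omega=B\setminus(x+\eps A)$, and define
\begin{gather*}
Z_x=\ind_{K\cap(x+\eps A)=\emptyset}\,e^{-\lambda m_B(K,x+\eps A)},\\
r_0=\sr_\Omega(x)-\log\eps,\qquad r_1=\sr_{\Omega\setminus K}(x)-\log\eps .
\end{gather*}
Suppose that $\dist(0,A)\ge e^{-T/2}$ and $\dist(x,K)\ge\eps e^{-T/2}$. Then $-T/2\le r_1\le r_0$, and \eqref{E:avoid} and Lemma \ref{L:loops} give, for all $\tau\ge T-2$,
\begin{equation}\label{E:key}
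\P^B\big(L\cap(x+\eps A[\tau])=\emptyset\big)=Z_x\Big(\frac{\tau+r_1}{\tau+r_0}\Big)^\lambda+O(\eps^4).
\end{equation}

Now we do the same for Brownian paths. An \emph{arc} is a Brownian motion started at some $y$ with $|y|=2$, stopped on $\partial B(0,3)$, and conditioned to end at some given point $z$. Write $H_\Omega$ for the Poisson kernel. For $0\notin A\subset\overline B(0,1)$, put $\Omega=B(0,3)\setminus A$ and
\begin{equation}\label{E:pq}
p=\frac{H_\Omega(y,z)}{H_{B(0,3)}(y,z)},\qquad q=\frac{G_\Omega(0,y)H_\Omega(0,z)}{H_{B(0,3)}(y,z)},\qquad r_A=\sr_\Omega(0).
\end{equation}
Thus $p$ is the probability that the arc avoids $A$, and $q\le C$.

\begin{lemma}\label{L:arcs}
Suppose that $p\le1-c$ for all $y,z$, and that $\dist(0,A)\ge e^{-T/2}$. For $\tau\ge T-2$, the probability that finitely many independent arcs all avoid $A[\tau]$ is
\[
\prod_j\Big(p_j-\frac{q_j}{\tau+r_A}\Big)+O(\eps^4),
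\]
uniformly in the number of arcs and in their endpoints.
\end{lemma}

\begin{proof}
For one arc, apply the strong Markov property on hitting $\overline B(0,e^{-\tau})$. Then use \eqref{E:hit}, and Harnack's inequality for $H_\Omega(\cdot,z)$. For $J$ arcs, the error is multiplied by at most $J(1-c/2)^{J-1}\le C$.
\end{proof}

\section{Blind tests and the recovery map}\label{S:blind}

In this section, $\lambda>0$ and $K\in\cF$ are arbitrary and deterministic.

\begin{definition}
A \emph{test} is a function of closed sets of the form $\varphi(F)=\sum_ic_i\ind_{F\cap A_i=\emptyset}$, where the sum is finite, the $A_i\subset\overline B(0,1)$ are compact, and $\sum_i|c_i|\le1$. It is \emph{$\eps$-blind} if $|\E\varphi(F)|\le\eps$ whenever $F$ is the union of a finite, possibly empty, family of independent arcs.
\end{definition}

For a test $\varphi$ and a Borel set $X$ at distance more than $\eps$ from $\C\setminus D$, we write
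\[
\varphi_x=\varphi\big(\eps^{-1}(L-x)\big),\qquad S(X,\varphi)=\int_X\varphi_x\,\d x .
\]

\begin{lemma}\label{L:noise}
Let $\varphi$ be $\eps$-blind and $\Omega\subset D$ open. Suppose that $B(x,4\eps)\subset\Omega\setminus K$ for all $x\in X$. Then $\E^\Omega|S(X,\varphi)|^l\le C_l\,\eps^l$ for every $l\ge1$.
\end{lemma}

\begin{proof}
Fix $u\in[0,8\eps)^2$ and let $X_u=X\cap(u+8\eps\Z^2)$. This set has $O(\eps^{-2})$ points. The discs $\overline B(x,3\eps)$, $x\in X_u$, are disjoint from each other and from $K$. From each loop that meets $K$, remove the pieces that start when it first hits $\overline B(x,2\eps)$ after a visit to $\partial B(x,3\eps)$, and end at the next visit to $\partial B(x,3\eps)$.

What remains determines which loops meet $K$, and does not enter the discs $B(x,2\eps)$. By the Markov property of the loop measure, given what remains, the removed pieces are independent rescaled arcs. Hence the variables $\varphi_x$, $x\in X_u$, are conditionally independent, are bounded by $1$, and have conditional means at most $\eps$ in absolute value. By Hoeffding's inequality, their sum has $L^l$-norm $O(\eps^{-1})$. Integrate over $u$ and apply Minkowski's inequality.
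\end{proof}

\noindent\textbf{The map $\cR$.}
Sections \ref{S:nonint} and \ref{S:int} define countably many families of tests. Each family has at most $n$ members at step $n$, and they are $\eps$-blind when $n$ is large. Enumerate the families, and let $\cT_n$ consist of the $\eps$-blind members at step $n$ of the first $n$ families. Thus $\#\cT_n\le n^2$.

Let $U$ be an open disc with rational centre and radius such that $\overline U\subset D$. Say that $U$ is \emph{flagged} if there is $\eta>0$ such that, for infinitely many $n$, some dyadic square $Q\subset U$ of side at least $\eps$ and some $\varphi\in\cT_n$ satisfy $|S(Q,\varphi)|\ge\eps^{1-\eta}$. This is a measurable property of $L\in\cF$. We define
\[
\cR(L)=D\setminus\bigcup_{U\text{ not flagged}}U .
\]
If $\overline U\cap K=\emptyset$, then Lemma \ref{L:noise}, a union bound over $O(n^2\eps^{-2})$ choices and the Borel--Cantelli lemma show that $U$ is almost surely not flagged. So $\cR(L)\subset K$ almost surely. To prove our theorems, it remains to show that each $U$ meeting $K$ is almost surely flagged.

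The next proposition reduces this to a bound on expectations. For a square $Q$ with centre $x_Q$ and side $\sigma$, set
\[
B_Q=B(x_Q,10\sigma),\qquad V_Q=|Q\cap K^{4\eps}| .
\]

\begin{proposition}\label{P:criterion}
Let $\eta,\beta>0$. Suppose that for infinitely many $n$ there are at least $\eps^{-\beta}$ dyadic squares $Q\subset U$, with a common side $\sigma\ge\eps$, and tests $\varphi_Q\in\cT_n$ such that
\begin{equation}\label{E:criterion}
\big|\E^{B_Q}S(Q,\varphi_Q)\big|\ge\eps^{1-\eta}+\eps^{\beta/10}V_Q .
\end{equation}
Then $U$ is almost surely flagged.
\end{proposition}

\begin{proof}
We only consider large values of $n$ as in the statement. Note that $\sigma\to0$. We can keep at least $\eps^{-\beta/2}/4$ of the squares so that their centres are at mutual distances at least $\sigma\eps^{-\beta/4}$. The discs $B_Q$ are then disjoint.

Let $J_Q$ be the event that $|S(Q,\varphi_Q)|\ge\eps^{1-\eta}/2$ when only the loops contained in $B_Q$ are used. The set $Q\cap K^{4\eps}$ contributes at most $V_Q$ to this integral, and Lemma \ref{L:noise} applies to the rest of $Q$. Hence
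\[
\big|\E^{B_Q}S(Q,\varphi_Q)\big|\le\eps^{1-\eta}/2+\P(J_Q)V_Q+C\eps,
\]
and \eqref{E:criterion} gives $\P(J_Q)\ge\eps^{\beta/10}$.

Let $I_Q$ be the event that no loop meets both $\overline B(x_Q,2\sigma)$ and $\C\setminus B_Q$. On $I_Q$, the loops not contained in $B_Q$ have no effect on $S(Q,\varphi_Q)$. The events $J_Q$ are independent of each other and of the family $(I_Q)$. By \eqref{E:mass}, $\P(I_Q)\ge\Lambda^{-C}$. Also by \eqref{E:mass}, the loops excluded by both $I_Q$ and $I_{Q'}$ have bounded mass when $Q\ne Q'$, so that $\P(I_Q\cap I_{Q'})\le C\,\P(I_Q)\P(I_{Q'})$. Thus $Y_n=\sum_Q\ind_{I_Q\cap J_Q}$ satisfies
\[
\E Y_n\to\infty,\qquad\E Y_n^2\le\E Y_n+C(\E Y_n)^2 .
\]
It follows that $\P(Y_n>0)\ge c$. The event $\mathcal A=\{Y_n>0\text{ infinitely often}\}$ has positive probability, and $U$ is flagged on $\mathcal A$.

We conclude with a zero--one law. Let $\mathcal A_r$ be the event $\mathcal A$ for the soup from which the loops of diameter at least $r$ have been deleted. Then $\mathcal A\subset\mathcal A_r$. Condition on the remaining loops, assume $\mathcal A_r$, and choose a square realising $I_Q\cap J_Q$ for infinitely many $n$. By \eqref{E:mass}, the probability that a deleted loop meets $\overline B(x_Q,2\sigma)$ tends to $0$. Hence, almost surely, infinitely many of the chosen squares still realise $I_Q\cap J_Q$ in the full soup. So $\mathcal A=\mathcal A_r$ up to a null set for every $r>0$, and Kolmogorov's law gives $\P(\mathcal A)=1$.
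\end{proof}

\section{Non-integer intensities}\label{S:nonint}

\subsection{The tests}
These tests depend on an integer $N\ge10$, a power of two $M\ge16$, and a point $\omega$ of the finite set
\[
E_M=\{\omega\in M^{-1}\Z^2:\ 1/2\le|\omega|\le3/4\}.
\]
Let $A=\overline B(\omega,1/M)$. This obstacle serves to penalise configurations with many arcs. Set $T=N\Lambda$ and
\[
k=\Big\lfloor\frac{\Lambda}{\sqrt{\log\Lambda}}\Big\rfloor,\qquad\tau_i=T\Big(1+\frac ik\Big),\qquad w(z)=\frac{12^{-k}\,Tz^{k-1}}{\prod_{i=0}^k(\tau_i-z)} .
\]
Let $c_i$ be the residue of $w$ at $\tau_i$. Then
\[
\sum_{i=0}^k|c_i|\le12^{-k}\sum_{i=0}^k\frac{(2k)^k}{i!\,(k-i)!}\le\Big(\frac{4e}{12}\Big)^k\le1,
\]
so $\varphi(F)=\sum_{i=0}^kc_i\ind_{F\cap A[\tau_i]=\emptyset}$ is a test.

\begin{lemma}\label{L:disctest}
The test $\varphi$ is $\eps$-blind for large $n$. Moreover, let $K$ be admissible, let $B\subset D$ be a disc containing $B(x,4\eps)$, and suppose that $\dist(x,K)\ge\eps e^{-T/2}$. Then
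\[
\E^B\varphi_x=\sin(\pi\lambda)\,\Xi_x+O(\eps^4)\qquad\text{with }\Xi_x\ge0 .
\]
We have $\Xi_x\ge\eps^{o(1)}$, uniformly in $x$ and $B$, if in addition
\begin{equation}\label{E:good}
\dist(x,K)\le\eps e^{-3k}\qquad\text{and}\qquad\dist(x+\eps\omega,K)\ge2\eps/M .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Gamma$ be a positively oriented contour with all the $\tau_i$ outside it, and let $f$ be bounded and holomorphic outside $\Gamma$. Since $w(z)=O(z^{-2})$ at infinity,
\begin{equation}\label{E:residue}
\sum_ic_if(\tau_i)=-\frac1{2\pi\mathrm i}\oint_\Gamma f(z)w(z)\,\d z .
\end{equation}
On any fixed circle $|z|=R_0$ we have $|w|\le(C/\Lambda)^k$. This is smaller than every power of $\eps$, because $k\log\Lambda/\Lambda\to\infty$.

For our obstacle, $p\le1-c$ and $|r_A|\le C$. If the constant $R_0$ is large, every factor $p_j-q_j/(z+r_A)$ has modulus at most $1$ on $\{|z|\ge R_0\}$. Blindness follows from Lemma \ref{L:arcs} and \eqref{E:residue}.

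For the second claim, we use \eqref{E:key}. We have $|r_0|\le C$, because $r_0$ lies between $\log\dist(0,A)$ and its value for the complement of $A$ in the sphere. Take $R_0\ge2|r_0|+1$. The function $f(z)=((z+r_1)/(z+r_0))^\lambda$ is holomorphic off the segment $[-r_0,-r_1]$, and $-r_1\le T/2$. Let $\Gamma$ be the circle $|z|=R_0$, together with the two sides of $[R_0,-r_1]$ if $-r_1>R_0$. On the circle $|f|\le(CT)^\lambda$, so its contribution is $O(\eps^4)$. On the upper and lower sides of the segment, $f$ has argument $\pi\lambda$ and $-\pi\lambda$ respectively. This gives the claim, with $\Xi_x=0$ if $-r_1\le R_0$, and otherwise
\[
\Xi_x=\frac{Z_x}\pi\int_{R_0}^{-r_1}\Big(\frac{-r_1-z}{z+r_0}\Big)^\lambda w(z)\,\d z .
\]
This is non-negative since $w>0$ on $(0,T)$.

Assume \eqref{E:good}. Then $Z_x\ge\Lambda^{-C}$ by \eqref{E:mass}, and $-r_1\ge3k-\log8$ by \eqref{E:koebe}. On $[k,2k]$,
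\[
w\ge12^{-k}\,Tk^{k-1}(2T)^{-k-1}=e^{-O(k\log\log\Lambda)}=\eps^{o(1)} .
\]
Hence $\Xi_x\ge\eps^{o(1)}$.
\end{proof}

\subsection{Proof of Theorem \ref{T:general}}
Let $K$ be admissible and let $U$ be a rational disc meeting $K$, with $\overline U\subset D$. Choose a closed dyadic square $Q_0\subset U$ such that $K\cap Q_0$ has upper Minkowski dimension greater than $1$. Put $V(r)=|Q_0\cap K^r|$. There are $\eta,\alpha\in(0,1/10)$ such that $V(r)\le r^{2\alpha}$ for all small $r$, while $V(r)\ge r^{1-3\eta}$ for arbitrarily small dyadic $r$. We fix $N$ so large that $V(\eps e^{-T/2})\le\eps^2$ for large $n$.

\smallskip\noindent\textbf{Step 1. Choice of the scale.}
Take a small dyadic $r_*$ with $V(r_*)\ge r_*^{1-3\eta}$, and let $\eps$ maximise $r^{-\alpha}V(r)$ over dyadic $r\le r_*$. In this way we obtain infinitely many $n$ such that
\begin{equation}\label{E:scale}
V(\eps)\ge\eps^{1-3\eta},\qquad V(2^{-j}\eps)\le2^{-\alpha j}V(\eps)\quad\text{for all }j\ge0 .
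\end{equation}
From now on $n$ is large and satisfies \eqref{E:scale}.

\smallskip\noindent\textbf{Step 2. Room for the obstacle.}
Let $Y$ be a maximal $10\eps$-separated set of points of $K\cap Q_0$ at distance at least $10\eps$ from $\partial Q_0$. Then $V(4\eps)\le C\eps^2\#Y+C\eps$, so $V(4\eps)\le C\eps^2\#Y$ by \eqref{E:scale}.

Call $y\in Y$ \emph{crowded} if $\dist(y+\eps\omega,K)<3\eps/M$ for all $\omega\in E_M$. In that case $K^{4\eps/M}$ covers an area at least $c\eps^2$ of $B(y,\eps)$. By \eqref{E:scale}, there are at most $CM^{-\alpha}\#Y$ crowded points, with $C$ independent of $M$. Fix $M$ so that this is at most $\#Y/2$.

Then there is one $\omega\in E_M$ such that $\dist(y+\eps\omega,K)\ge3\eps/M$ for at least $c\,\#Y$ points $y\in Y$. Let $G$ be the union of the discs $B(y,\eps e^{-3k})$ around these points. Every $x\in G$ satisfies \eqref{E:good}, and
\[
\vartheta:=\frac{|G|}{2V(4\eps)}\ge ce^{-6k}=\eps^{o(1)} .
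\]

\smallskip\noindent\textbf{Step 3. Many squares.}
Consider the additive function $\nu(Q)=|G\cap Q|-\vartheta V_Q$. We have $\nu(Q)\le|Q|$ and $\nu(Q_0)=|G|/2\ge\eps^{1-3\eta+o(1)}$. Call $Q$ \emph{heavy} if $\nu(Q)\ge\eps^{1-2\eta}$. Subdivide $Q_0$ in $J=\lceil5/\eta\rceil$ generations, dividing sides by $2^{\lfloor\eta n/8\rfloor}$ each time. All the sides that occur are at least $\eps$. Put $\beta=\eta/(4J)$. We claim that some generation contains at least $\eps^{-\beta}$ heavy squares.

Suppose not, and let $\nu(Q)\ge\eps^{1-5\eta/2}$. The square $Q$ has at most $\eps^{-\eta/4}$ children, so those that are not heavy contribute at most $\nu(Q)/2$. Some child $Q'$ therefore has $\nu(Q')\ge\eps^\beta\nu(Q)/2$. Starting from $Q_0$, we can repeat this $J$ times. We end with a square of area $O(\eps^{5/4})$ on which $\nu\ge\eps^{1-5\eta/2}$, which is absurd.

\smallskip\noindent\textbf{Step 4. Conclusion.}
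Let $\varphi$ be the test with parameters $N,M,\omega$, and let $Q$ be heavy. Integrate Lemma \ref{L:disctest} over $Q$. The excluded points have total area at most $\eps^2$. Since $\sin(\pi\lambda)\ne0$,
\[
\big|\E^{B_Q}S(Q,\varphi)\big|\ge\eps^{o(1)}|G\cap Q|-C\eps^2\ge\eps^{o(1)}\big(\eps^{1-2\eta}+V_Q\big).
\]
So \eqref{E:criterion} holds, and $U$ is almost surely flagged by Proposition \ref{P:criterion}.\qed

\section{Integer intensities and the proof of Theorem \ref{T:sle}}\label{S:int}

We use the following facts on chordal SLE$_\kappa$ from $0$ to $\infty$ in $\H$, for $\kappa<8/3$. The curve $\gamma$ is parametrised by capacity, and $\hat f_t:\H\to\H\setminus\gamma[0,t]$ is the centred inverse Loewner map. The constants in (iii) and (iv) are uniform for $z,z'$ in a compact subset of $\H$ and small $r$.
\begin{enumerate}
\item[(i)] Almost surely, $\hat f_t(\mathrm iy)\to\gamma(t)$ as $y\to0$, locally uniformly in $t$ \cite{RS05}. Every non-trivial compact subarc has Minkowski dimension $d$ \cite{RS05,Bef08,LR15}.
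\item[(ii)] Let $A$ be a hull with $0\notin A$, and let $\Phi_A:\H\setminus A\to\H$ be conformal with $\Phi_A(0)=0$ and $\Phi_A(z)\sim z$ at infinity. Then
\[
\E\big[\ind_{\gamma\cap A=\emptyset}\,e^{-\lambda(\kappa)m_\H(\gamma,A)}\big]=\Phi_A'(0)^h,
\]
and $\Phi_A'(0)$ is the probability that a Brownian excursion from $0$ to $\infty$ avoids $A$ \cite{LSW03,LW04,Vir03}.
\item[(iii)] We have $\P(z\in\gamma^r)\le Cr^{2-d}$ and $\P(z,z'\in\gamma^r)\le Cr^{2(2-d)}|z-z'|^{d-2}$ \cite{Bef08,LWs13}.
\item[(iv)] Let $\zeta$ be the first time at which the conformal radius of $\H\setminus\gamma[0,t]$ seen from $z$ equals $r$. With probability at least $cr^{2-d}$, we have $\zeta<\infty$ and $\arg\hat f_\zeta^{-1}(z)\in[\pi/4,3\pi/4]$; see \cite[Section 2]{LWs13}.
\item[(v)] The probability that $\gamma$ returns to $B(0,1)$ after reaching $\partial B(0,u)$ is at most $Cu^{1-8/\kappa}$ \cite{FL15}.
\end{enumerate}

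By (i) and transience, the trace in $D$ is almost surely admissible. So Theorem \ref{T:general} proves Theorem \ref{T:sle} when $\lambda(\kappa)\notin\Z$. In the rest of this section $\lambda=\lambda(\kappa)$ is an integer and $\kappa\ne2$. Then $\kappa<2$, and \eqref{E:param} gives
\begin{equation}\label{E:gap}
\lambda=\frac{8-3\kappa}2\,h>h .
\end{equation}

\subsection{The tests}
The obstacle is now a segment with a gap, $A_s=[-1,-s]\cup[s,1]$, and the small disc sits in the gap. The parameters are the integer $\lambda$, an integer $N\ge10$ and rationals $0<b<a<1/2$. Put $T=N\Lambda$, $t_i=i/(\lambda T)$, and
\[
\varphi^s(F)=2^{-\lambda}\sum_{i=0}^\lambda(-1)^i\binom\lambda i\ind_{F\cap A_s[1/t_i-r_{A_s}]=\emptyset}.
\]
Let $n_0=\lceil2/b\rceil$ and $\prod_{l=0}^{n_0-1}(X-2^{-l})=\sum_{l=0}^{n_0}\pi_lX^l$. For integers $j$ with $bn\le j\le an$, our tests are
\[
\psi^j=c_0\sum_{l=0}^{n_0}\pi_l\,2^{2\lambda l}\,\varphi^{2^{-j-l}},\qquad c_0^{-1}=\sum_{l=0}^{n_0}|\pi_l|\,2^{2\lambda l}.
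\]
We also introduce a weight that records a passage of $K$ close to the middle of the gap:
\[
W_x^s=\ind_{K\cap(x+\eps A_s)=\emptyset}\;\ind_{\dist(x,K)\le s\eps/20}\;e^{-\lambda m_{B(x,4\eps)}(K,\,x+\eps A_s)}.
\]
It depends only on $K\cap B(x,4\eps)$.

\begin{lemma}\label{L:gaptest}
The tests $\psi^j$ are $\eps$-blind for large $n$. Moreover, let $K$ be admissible, $s\in[\eps,1/2]$, and let $B\subset D$ be a disc containing $B(x,4\eps)$. If $\dist(x,K)\ge\eps e^{-T/2}$, then
\[
\E^B\varphi^s_x\ge\Lambda^{-C}W_x^s-C\eps^4 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{L:analytic} below, the quantities $p,q$ of \eqref{E:pq} for $A=A_s$ extend holomorphically to $|s|<s_0$, with $|p|\le1-c$ and $|q|\le C|s|^2$. For any family of arcs, the polynomial $\prod(p-tq)$ is thus bounded by $1$ for $|t|\le c|s|^{-2}$. By Cauchy's estimate, its $\lambda$-th derivative is $O(|s|^{2\lambda})$ for $t\in[0,1]$. Lemma \ref{L:arcs} shows that the union $F$ of the arcs satisfies
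\[
\E\varphi^s(F)=s^{2\lambda}Y(s)+O(\eps^4),
\]
where $Y$ is holomorphic in a fixed disc around $0$ and is bounded there uniformly over all families of arcs. The operator $Y\mapsto\sum_l\pi_lY(2^{-j-l})$ kills polynomials of degree less than $n_0$. Hence $\E\psi^j(F)=O(2^{-jn_0}+\eps^4)=O(\eps^2)$.

For the second claim, set $g=r_0-r_1\ge0$ and $\varsigma=r_0-r_{A_s}$. By \eqref{E:koebe}, $\log s\le r_{A_s}\le r_0\le\log(8s)$, so $\varsigma\in[0,\log8]$. For $\tau=1/t-r_{A_s}$, the main term of \eqref{E:key} is $Z_xu(t)^\lambda$, where
\[
u(t)=1-\frac{gt}{1+\varsigma t}.
\]
On $[0,1/T]$ we have $(-1)^lu^{(l)}\ge0$ for all $l\ge0$, since $g\le T/2+C$. By Leibniz's rule, $(-1)^\lambda(u^\lambda)^{(\lambda)}\ge|u'|^\lambda$. Therefore $\E^B\varphi^s_x\ge cZ_x(g/T)^\lambda-C\eps^4$. If $W^s_x>0$, then $g\ge\log(20/8)$ by \eqref{E:koebe}, and $Z_x\ge\Lambda^{-C}W^s_x$ by \eqref{E:mass}.
\end{proof}

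\subsection{SLE passes through many gaps}
We now take $K=\gamma$, the SLE trace in $D$. Set $\eta=\beta=(d-1)/20$ and $s=2^{-\lfloor an\rfloor}$. Call a square $Q$ \emph{rich} if
\begin{equation}\label{E:rich}
\int_QW^s_x\,\d x>s^{\lambda+h}V_Q+\eps^{1-2\eta}.
\end{equation}
The integral is at most $V_Q$, so a rich square has $V_Q\ge\eps^{1-2\eta}$.

\begin{proposition}\label{P:rich}
Let $a$ be small enough. Almost surely, for every open set $U$ meeting $\gamma$, there are infinitely many $n$ for which $U$ contains at least $\eps^{-\beta}$ rich dyadic squares with a common side $\sigma\ge\eps$.
\end{proposition}

\begin{proof}
Let $f_t:\H\to D\setminus\gamma[0,t]$ be the composition of $\hat f_t$ with the uniformising map of $D$. Fix a compact interval $I\subset(0,\infty)$ with rational endpoints. Cut it into $m=\lceil\eps^{-2\beta}\rceil$ equal parts at times $v_0<\dots<v_m$, and set
\[
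z_j=f_{v_j}(\mathrm i/m),\qquad\delta_j=m^{-1}|f_{v_j}'(\mathrm i/m)| .
\]
Let $Q_j$ be a dyadic square containing $z_j$, with side in $(\delta_j/200,\delta_j/100]$. By Koebe's theorems, $B(z_j,\delta_j/8)\subset f_{v_j}(B(\mathrm i/m,1/(2m)))$, the map $f_{v_j}$ has bounded distortion on the latter disc, and $\delta_j\ge m^{-2}|f'_{v_j}(\mathrm i)|$. So almost surely, for large $n$, all the $\delta_j$ are at least $m^{-3}$. By (i), if $\gamma(I)\subset U$ then all the $Q_j$ lie in $U$ for large $n$.

In Steps 1 and 2 we condition on $\gamma[0,v_j]$, assume $\delta_j\ge m^{-3}$, and write $\chi=(\eps/\delta_j)^{2-d}$.

\smallskip\noindent\textbf{Step 1. One gap.}
We claim that $\E W^s_x\ge c\chi s^{2h}$ for $x\in Q_j$. Stop the curve when the conformal radius seen from $x$ equals $100\eps$. Let $\Psi$ map the remaining domain onto $\H$, sending the tip to $0$ and the target to $\infty$, with $|\Psi(x)|=1$. By (iv), with probability at least $c\chi$ the stopping time is finite and $\arg\Psi(x)\in[\pi/4,3\pi/4]$. We work on this event.

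The maps $z\mapsto\Psi(x+\eps z)$ are univalent on $B(0,25)$ and range over a compact family. Hence we can extend the arc $\Psi([x-4\eps,x+4\eps])$, outside $\Psi(B(x,4\eps))$, to a crosscut of $\H$ joining $-2$ to $2$, in such a way that the crosscuts range over a compact family of smooth simple arcs. Remove from the crosscut the image of the interval $(x-s\eps/20,x+s\eps/20)$. What remains is a hull $A^*$ made of two slits.

A positive harmonic function that vanishes on a smooth arc is comparable to the distance to that arc. So a Brownian excursion from $0$ reaches $\Psi(B(x,s\eps/100))$ without touching $A^*$ with probability at least $cs$, and from there it escapes to infinity without touching $A^*$ with probability at least $cs$. Thus $\Phi'_{A^*}(0)\ge cs^2$.

If the image of the rest of the curve avoids $A^*$, then it passes through the gap, and both indicators in $W^s_x$ equal $1$. The stopped curve does not meet $B(x,4\eps)$, so the loop mass in $W^s_x$ is at most the mass of the loops in $\H$ that meet both $A^*$ and the image of the rest of the curve. The claim follows from (ii).

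\smallskip\noindent\textbf{Step 2. One square.}
By (iii), $\E V_{Q_j}\le C\chi\delta_j^2$ and $\E V_{Q_j}^2\le C(\chi\delta_j^2)^2$. Let $X$ be the left side of \eqref{E:rich} minus its right side, for $Q=Q_j$. By Step 1,
\[
\E X\ge\chi\delta_j^2\,\big(cs^{2h}-Cs^{\lambda+h}\big)-\eps^{1-2\eta}.
\]
Here $\chi\delta_j^2\ge c\,\eps^{2-d+12\beta}=c\,\eps^{1-8\eta}$. By \eqref{E:gap}, it follows that $\E X\ge c\chi\delta_j^2s^{2h}$ for small $a$ and large $n$. Since $X\le V_{Q_j}$, the Cauchy--Schwarz inequality shows that $Q_j$ is rich with probability at least $cs^{4h}$. For small $a$, this is at least $2m^{-1/8}$.

\smallskip\noindent\textbf{Step 3. Many squares.}
Say that $j$ is \emph{revisited} if $\gamma[v_{j+1},\infty)$ meets $B(z_j,\delta_j/8)$. By time $v_{j+1}$, the curve $f_{v_j}^{-1}(\gamma)$ has reached distance $cm^{-1/2}$ from the origin. If $j$ is revisited, this curve returns later to $B(0,2/m)$. By (v), this has conditional probability at most $C/m$ given $\gamma[0,v_j]$.

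Let $E_j$ be the event that $\delta_j<m^{-3}$, or that $Q_j$ is rich for the truncated curve $\gamma[0,v_{j+1}]$. By Step 2, the conditional probability of $E_j$ given $\gamma[0,v_j]$ is at least $m^{-1/8}$. Chebyshev's inequality for the associated martingale shows that at least $m^{7/8}/2$ of the $E_j$ occur, with probability tending to $1$. The expected number of revisited indices is bounded. So with probability tending to $1$, at least $m^{3/4}$ indices are not revisited and have a rich square.

These squares are distinct. Indeed, if $j<j'$ and $Q_{j'}$ is rich, the curve comes within $4\eps$ of $Q_{j'}$ after time $v_{j'}$, so $Q_j=Q_{j'}$ would make $j$ revisited. Their sides exceed $\eps$ and take $O(\log m)$ values, so at least $m^{1/2}\ge\eps^{-\beta}$ of them have a common side. Almost surely this happens for infinitely many $n$, for every $I$ at once.
\end{proof}

\subsection{End of the proof of Theorem \ref{T:sle}}
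Fix a rational $a$ as in Proposition \ref{P:rich} with $2\lambda a<\beta/10$, and a rational $b>0$ with $4\lambda b\le(\lambda-h)a$. Condition on $\gamma$, assumed admissible and satisfying the conclusion of that proposition. Let $U$ be a rational disc meeting $\gamma$, with $\overline U\subset D$. Choose $N$ so that, for large $n$, the points of $U$ within $\eps e^{-T/2}$ of $\gamma$ have total area at most $\eps^2$.

Let $Q\subset U$ be a rich square given by Proposition \ref{P:rich}, and put
\[
u_j=2^{2\lambda j}\,\E^{B_Q}S\big(Q\cap\gamma^{4\eps},\varphi^{2^{-j}}\big),\qquad\Delta_j=\sum_{l=0}^{n_0}\pi_lu_{j+l}.
\]
Write $j_0=\lceil bn\rceil$ and $j_1=\lfloor an\rfloor$. Tests are bounded by $1$, so $|u_j|\le C\eps^{-2\lambda b}V_Q$ for $j_0\le j<j_0+n_0$. On the other hand, Lemma \ref{L:gaptest} and \eqref{E:rich} give
\[
u_{j_1}\ge\eps^{-(\lambda-h)a+o(1)}V_Q\ge\eps^{-4\lambda b+o(1)}V_Q .
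\]
The roots of $\sum_l\pi_lX^l$ are simple and lie in $(0,1]$, so the powers of its companion matrix are bounded. Consequently
\[
|u_{j_1}|\le C\max_{j_0\le j<j_0+n_0}|u_j|+C\sum_{j=j_0}^{j_1-n_0}|\Delta_j| .
\]
For large $n$, there is therefore some $j\in[j_0,j_1]$ with $|\Delta_j|\ge V_Q$. Applying Lemma \ref{L:noise} to $Q\setminus\gamma^{4\eps}$, we get
\[
\big|\E^{B_Q}S(Q,\psi^j)\big|\ge c_0\,2^{-2\lambda j}|\Delta_j|-C\eps\ge c_0\,\eps^{2\lambda a}V_Q-C\eps .
\]
Since $V_Q\ge\eps^{1-2\eta}$, this implies \eqref{E:criterion}. By Proposition \ref{P:criterion}, $U$ is almost surely flagged. Hence $\cR(L(\gamma))=\gamma$ almost surely.\qed

\section{Open questions}\label{S:open}

At integer intensities our argument needs the set to pass through narrow gaps often enough, and we have checked this only for SLE.

\begin{open}
Does Theorem \ref{T:general} hold for integer $\lambda\ge2$?
\end{open}

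Our tests are designed to ignore Brownian paths. They cannot find SLE$_2$ at $\lambda=1$, nor the loop-catchers of \cite{Cai26}. We expect that no map recovers SLE$_2$, because a Brownian trace does not record the order in which its parts were travelled, but we do not prove this.

Finally, for a curve of dimension $1$ the signal is no larger than the noise in Lemma \ref{L:noise}.

\begin{open}
For $\lambda>1$, is there one measurable map that recovers every connected set from its decoration, with no assumption on dimension?
\end{open}

\appendix
\section{Analyticity in the width of the gap}\label{A:gap}

\begin{lemma}\label{L:analytic}
For $A=A_s$, the quantities $p$ and $q$ of \eqref{E:pq} extend holomorphically to a disc $|s|<s_0$, with $|p|\le1-c$ and $|q|\le C|s|^2$. The constants are uniform in $y$ and $z$.
\end{lemma}

\begin{proof}
For $s\ge0$, write $\Omega_s=B(0,3)\setminus A_s$ and $\Sigma_s=\C\setminus\{\xi\in\R:|\xi|\ge s\}$. Let $v_s$ be either $H_{\Omega_s}(\cdot,z)$ or $G_{\Omega_s}(\cdot,y)$, and let $f$ be its restriction to $[-s,s]$. Denote by $Pf$ and $P_\infty f$ the bounded harmonic functions in $\Omega_0$ and $\Sigma_0$ with boundary values $f$ on both sides of $[-s,s]$, and $0$ elsewhere. Then $v_s=v_0+Pf$.

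The function $u=v_0+(P-P_\infty)f$ is harmonic in both halves of $B(0,1)$ and vanishes on $(-1,1)$. The sum of its two inward normal derivatives on this segment has the form
\[
J(\xi)=J_0(\xi)+\int_{-s}^s\mathsf k(\xi,\xi')f(\xi')\,\d\xi' .
\]
Here $J_0$ comes from $v_0$, and $\mathsf k$ is a sum of mixed normal derivatives of $G_{\Omega_0}-G_{\Sigma_0}$. For each choice of sides, this difference is bounded near the origin, is harmonic in each variable, and vanishes when either variable is on the segment. By Schwarz reflection, $J_0$ and $\mathsf k$ extend holomorphically to a fixed complex neighbourhood of the origin, with bounds uniform in $y,z$.

Now $v_s=u+P_\infty f$ is harmonic across $(-s,s)$. So $P_\infty f$ is the Green potential in $\Sigma_s$ of the measure $J(\xi)\,\d\xi/(2\pi)$ on $(-s,s)$. By scaling, $F(\xi)=f(s\xi)$ satisfies
\[
F(\xi)=\frac s{2\pi}\int_{-1}^1G_{\Sigma_1}(\xi,\xi')\Big(J_0(s\xi')+s\int_{-1}^1\mathsf k(s\xi',s\xi'')F(\xi'')\,\d\xi''\Big)\d\xi' .
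\]
For small complex $s$, a Neumann series solves this equation uniquely in $C([-1,1])$. The solution is holomorphic in $s$ and satisfies $\|F\|_\infty\le C|s|$.

The numerator of $q$ is the product of the two values of $F(0)$, which gives the claim for $q$. For $p$, take $v_s=H_{\Omega_s}(\cdot,z)$. The Poisson kernel of $\Omega_0$ from $y$ is analytic near $0$ on each side of the segment, so $Pf(y)$ is holomorphic in $s$ and is $O(|s|^2)$. At $s=0$, the number $p$ is the probability that an arc avoids $[-1,1]$, which is bounded away from $1$.
\end{proof}

\end{document}
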